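\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{re}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Large advection and subellipticity]
{The Principal Eigenvalue under Large Analytic Advection and a Criterion for the Subellipticity of Tube Systems of Complex Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\it Abstract:}
Let $m$ be real analytic on a domain of $\bR^n$. The complex vector fields $\partial_{x_j}+i(\partial_{x_j}m)\partial_\theta$ are hypoelliptic when $m$ has no local extremum, but for $n\ge2$ they need not be subelliptic. We give a necessary and sufficient condition for subellipticity in every dimension, and we determine the critical exponent of the gain or loss of derivatives. This amounts to finding the order, as $s\to\infty$, of the principal Dirichlet eigenvalue of
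\[
-\Delta\varphi-2s\nabla m\cdot\nabla\varphi=\lambda\varphi .
\]
We compute this eigenvalue, up to powers of $\log s$, by a min--max over paths, with no restriction on the degeneracy of $m$. The loss of derivatives never exceeds $(n-1)/4$, which is sharp. In a family of polynomials with the same monomials, the critical exponent fills an interval around $0$; in particular it can be irrational.

\section{Introduction}

Let $\Omega\subset\bR^n$, $n\ge2$, be a bounded domain with real analytic boundary, for instance a ball, and let $m$ be real analytic near $\overline\Omega$. This paper deals with the tube system
\begin{equation}\label{sys}
L_j=\partial_{x_j}+i\,(\partial_{x_j}m)(x)\,\partial_\theta,\qquad 1\le j\le n,\quad (x,\theta)\in\Omega\times\bR .
\end{equation}
It is called {\it subelliptic} if, for some $\varepsilon\in(0,1]$,
\begin{equation}\label{sub}
\|u\|_{H^\varepsilon}\le C\Big(\sum_j\|L_ju\|_{L^2}+\|u\|_{L^2}\Big),\qquad u\in C_c^\infty(\Omega\times(-1,1)).
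\end{equation}
It is subelliptic at a point if this holds on some ball centred there. To measure a possible loss of derivatives we also consider, for $\varepsilon\in\bR$,
\begin{equation}\label{loss}
\|(1+|D_\theta|)^\varepsilon u\|_{L^2}\le C\sum_j\|L_ju\|_{L^2},\qquad u\in C_c^\infty(\Omega\times\bR).
\end{equation}

The Fourier transform in $\theta$ turns both estimates into lower bounds for the principal eigenvalue $\lambda_1(s)=\lambda_1(s,m)$ of
\[
-\Delta\varphi-2s\nabla m\cdot\nabla\varphi=\lambda\varphi\ \text{ in }\Omega,\qquad \varphi=0\ \text{ on }\partial\Omega,
\]
and for $\lambda_1(s,-m)$. Indeed, with $w=e^{sm}\varphi$,
\begin{equation}\label{var}
\lambda_1(s)=\inf_{\varphi\in C_c^\infty(\Omega)}\frac{\int|\nabla\varphi|^2e^{2sm}}{\int\varphi^2e^{2sm}}
=\inf_{w\in C_c^\infty(\Omega)}\frac{\int|\nabla w-sw\nabla m|^2}{\int w^2}.
\end{equation}
Our goal is to find the order of $\lambda_1(s)$, and with it the functions $m$ for which \eqref{sys} is subelliptic. We review what is known before stating the results.

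\subsection{Earlier studies}
By the work of Tr\`eves \cite{Tr} and Maire \cite{Ma}, \eqref{sys} is hypoelliptic if and only if $m$ has no local extremum. For $n=1$ it is then subelliptic. As recounted in \cite{DH1}, the same was believed for $n\ge2$ for about twenty-five years. However, Maire's estimate is in the supremum norm in $x$, and in $L^2$ it allows a loss of $n/2$ derivatives. Journ\'e and Tr\'epreau \cite{JT} showed that a loss does occur: they found hypoelliptic polynomial systems which lose almost $(n-1)/4$ derivatives.

This raised the problem of deciding which analytic systems \eqref{sys} are subelliptic. The stronger property of maximal hypoellipticity is treated in \cite{HNo,HN}. Derridj and Helffer \cite{DH1,DH2} proved subellipticity for quasihomogeneous $m$, mainly with $n=2$, by constructing families of curves along which $m$ increases and whose Jacobian is bounded below. Li and Xu \cite{LX} gave another sufficient condition. We know of no necessary and sufficient condition, even for $n=2$.

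The eigenvalue $\lambda_1(s)$ has a separate history. Devinatz, Ellis and Friedman \cite{DEF} found its growth rate for special drifts. For the Neumann problem with a bounded potential, Chen and Lou \cite{CL} determined the limit when all critical points are non-degenerate. Peng and Zhou \cite{PZ} removed non-degeneracy on an interval and allowed general boundary conditions. They showed that a flat piece of $m$ acquires a Dirichlet condition at an end beyond which $m$ rises, and a Neumann condition at an end beyond which $m$ falls. In particular, under their assumptions the Dirichlet eigenvalue tends to infinity exactly when $m$ has no interior local maximum. The examples of \cite{JT} show that this fails for $n\ge2$.

\subsection{Our main results}
We assume throughout that
\begin{equation}\label{H}
\text{$m$ has no local maximum, strict or not, in a neighbourhood of $\overline\Omega$.}
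\end{equation}

Some notation is needed. A {\it stratification} of a compact set $Z$ is a filtration $Z^0\subset Z^1\subset\dots\subset Z$ by compact subanalytic sets such that each $Z^k\setminus Z^{k-1}$ is empty or an analytic manifold of real dimension $k$. The components of these manifolds are the {\it strata}. A vector field is {\it stratified} if it is tangent to the strata.

Fix a connected compact subanalytic neighbourhood $K$ of $\overline\Omega$ in $\bC^n=\bR^{2n}$ near which $m$ is holomorphic. Fix also a closed ball $X\supset K$ centred at $0$, and put $J=[\min_{\overline\Omega}m-2,\max_{\overline\Omega}m+2]$. For $k\ge1$, let $\Sigma_{\tau,k}$ be the set of points of $K$ where $m-\tau$ vanishes to order at least $k$. It is empty for all $\tau$ once $k$ is large. A family $(X^k_\tau)$, $\tau\in J$, of stratifications of $X$ is called {\it admissible} if the following hold.

\begin{itemize}
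\item[(A1)] The sets $\{0\}$, $X\cap\bR^n$, $\overline\Omega$, $\partial\Omega$, $K$ and $\Sigma_{\tau,k}$ are unions of strata.
\item[(A2)] Each set $\{(z,\tau):z\in X^k_\tau\}$ is subanalytic.
\item[(A3)] There is $C_0\ge1$, independent of $\tau$, with this property. Let $k\ge1$, $z\in X^k_\tau\setminus X^{k-1}_\tau$, and let $e$ be tangent to the stratum at $z$ with $|e|\le\dist(z,X^{k-1}_\tau)$. Then some $C_0$-Lipschitz stratified field on $X$ vanishes on $X^{k-1}_\tau$ and equals $e$ at $z$.
\end{itemize}

Admissible families always exist (Lemma \ref{lstrat}), and they do not involve $s$. Fix one, and define
\[
\rho_{s,\tau}(y)=\prod_{j=0}^{n-1}\Big(\frac1s+\dist(y,X^j_\tau)\Big),
\]
\begin{equation}\label{Lam}
\Lambda(s)=\sup_{\substack{x\in\Omega,\ \tau\in J\\ |m(x)-\tau|\le1/s}}\ \inf_\gamma
\int_\gamma\Big(\frac{\rho_{s,\tau}(x)}{\rho_{s,\tau}(y)}\Big)^{1/2}e^{s(m(x)-m(y))}\,|dy| .
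\end{equation}
Here $\gamma$ runs over the rectifiable paths in $\overline\Omega$ from $x$ to $\partial\Omega$.

\begin{theo}\label{th1}
There is $C>0$ such that, for all large $s$,
\[
C^{-1}(\log s)^{-5n-2}\le\lambda_1(s)\,\Lambda(s)^2\le C(\log s)^{5n}.
\]
\end{theo}

\begin{theo}\label{th2}
The limit
\[
\sigma(m)=-\lim_{s\to\infty}\frac{\log\Lambda(s)}{\log s}=\lim_{s\to\infty}\frac{\log\lambda_1(s)}{2\log s}
\]
exists. Moreover $\lambda_1(s)\ge c\,s^{-(n-1)/2}$ for some $c>0$ and all $s\ge1$. There are polynomials without local extrema for which $\sigma(m)$ is arbitrarily close to $-(n-1)/4$.
\end{theo}

We turn to the vector fields. Since subellipticity implies hypoellipticity, only functions without local extrema need be considered.

\begin{theo}\label{th3}
Assume that $m$ and $-m$ satisfy \eqref{H}, and put $\sigma_0=\min\{\sigma(m),\sigma(-m)\}$.
\begin{itemize}
\item[(i)] The system \eqref{sys} is subelliptic if and only if $\sigma_0>0$. Equivalently, the quantity \eqref{Lam} is $O(s^{-\varepsilon})$ for some $\varepsilon>0$, both for $m$ and for $-m$.
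\item[(ii)] Estimate \eqref{loss} holds for $\varepsilon<\sigma_0$ and fails for $\varepsilon>\sigma_0$. The same is true of \eqref{sub} for $\varepsilon\in(0,1]$.
\item[(iii)] Estimate \eqref{loss} always holds with $\varepsilon=-(n-1)/4$, and no larger number has this property.
\end{itemize}
\end{theo}

One might hope to read $\sigma_0$ off a Newton polyhedron. The last result rules this out.

\begin{theo}\label{th4}
Let $\Omega\subset\bR^3$ be a ball centred at $0$, let $0<b<1$, and put
\[
m_b(x,y,z)=b\,x^{96}-(y+x^8)^{12}-z^4-y^4z^2 .
\]
Then $m_b$ has no local extremum and $\sigma_0=\sigma(m_b)=(2b-1)/96$. Hence the system is hypoelliptic for every $b$, and subelliptic exactly when $b>1/2$.
\end{theo}

\begin{re}
(i) The number $\rho_{s,\tau}(y)$ is, up to logarithms, the volume of a curved box around $y$ on which $e^{2sm}$ is essentially constant. Thus \eqref{Lam} compares the mass near $x$ with the resistance met on the best way out. It is an $n$-dimensional counterpart of Muckenhoupt's criterion \cite{Mu}.

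(ii) By Theorem \ref{th1}, changing the admissible family changes $\Lambda$ by at most a power of $\log s$. So $\sigma(m)$ does not depend on this choice.

(iii) We have not optimized the logarithms, and we do not decide whether the estimates hold at the endpoint $\varepsilon=\sigma_0$. Nothing is claimed for functions $m$ which are merely smooth.
\end{re}

Our argument has a parallel in the way in which \cite{PZ} dispenses with non-degeneracy. There the form in \eqref{var} is estimated along an interval on which $m$ is monotone, from a point where $w$ may be large to one where it is known to be small. We regard each layer $\{|m-\tau|\le1/s\}$ as a flat piece, absorbing above and reflecting below, and run a one-dimensional estimate along a path leaving it.

For $n\ge2$ a single path carries no $L^2$ mass, so it must be thickened, as in \cite{HKS,DH1}. The new step is to move all paths by one random bi-Lipschitz map which nearly preserves $m$. This map is built from Mostowski's Lipschitz stratifications, and it spreads each point $y$ over a volume close to $\rho_{s,\tau}(y)$. Because $1/\rho_{s,\tau}$ has a logarithmically bounded integral, the resulting bound is matched by the test function of the length--area method.

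Section 2 treats the principal eigenvalue and proves Theorems \ref{th1} and \ref{th2}. Section 3 treats the vector fields and proves Theorems \ref{th3} and \ref{th4}.

\section{The principal eigenvalue: Proof of Theorems \ref{th1} and \ref{th2}}

From now on $s$ is large, $t=1/s$ and $\kappa=\log s$. Positive constants $c,C$ do not depend on $s$, $\tau$ or the points considered, and $A\asymp B$ means $cB\le A\le CB$. We write
\[
r_j=\dist(\cdot,X^j_\tau),\qquad \rho=\rho_{s,\tau},\qquad W=\rho\,e^{2sm}.
\]
Note that $t^n\le\rho\le C$, and that $W$ changes by a bounded factor over distances $O(t)$.

We use three published results. ``Definable'' refers to the o-minimal structure $\bR_{\rm an,exp}$ of \cite{DM}.

\begin{itemize}
\item[(R1)] (Mostowski \cite{Mo}, Parusi\'nski \cite{P1,P2}.) Let $Z\subset\bR^N$ be compact and subanalytic, and take finitely many compact subanalytic subsets, one of which is a point. There is a stratification of $Z$ in which these subsets are unions of strata, and a constant $C$, with the following property. If $S$ is compact and $Z^{k-1}\subset S\subset Z^k$, every $M$-Lipschitz stratified field on $S$ extends to a $CM$-Lipschitz stratified field on $Z^k$, and hence on $Z$.
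\item[(R2)] (Kurdyka--Parusi\'nski \cite{KP}.) Each member of a definable family of compact sets is a union of a bounded number of closed pieces, forming definable families, in each of which any two points $y,y'$ are joined by a path of length at most $C|y-y'|$.
\item[(R3)] (Yomdin--Comte \cite{YC}.) In a bounded subanalytic family of sets of dimension at most $j$, the part of any member lying in a ball of radius $R$ is covered by $C(R/r)^j$ balls of radius $r$, for $r\le R$.
\end{itemize}

The flow of a Lipschitz stratified field preserves each stratum. This follows from uniqueness for ordinary differential equations, by induction on the dimension of the stratum.

\subsection{Stratifications and random maps}
Uniform families of Lipschitz stratifications are also studied in \cite{HY}. We derive what we need from (R1).

\begin{lem}\label{lstrat}
An admissible family exists.
\end{lem}

\begin{proof}
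Rescale so that $X$ is the unit ball. For a single value $\tau_*$, (R1) gives (A1) and (A3). By compactness of $J$, it suffices to treat also $\tau=\tau_*+h$ for small $h>0$; the values $\tau_*-h$ are handled in the same way.

Let $\iota(z,h)=(h^2z,h)$. Apply (R1) to $Z=\iota(X\times[0,1])$, to the origin, and to the sets $\iota(\{(z,h):z\in A_{\tau_*+h}\})$, where $A_\tau$ is any of the sets in (A1). One of these is the axis $z=0$. For small $h$, the point $p=(0,h)$ lies on a one-dimensional stratum in the axis, and $\dist(p,Z^0)=h$. So there is a $C$-Lipschitz stratified field $T$ on $Z$ with $T(p)=(0,h)$.

On $N_h=Z\cap\{(z',h'):|h'-h|\le h^2\}$ we have $T=(0,h)+O(h^2)$. Divide $T$ by its last component. The resulting field $T'$ on $N_h$ is stratified and $(C/h)$-Lipschitz, and $|T'|\le2$. In particular the strata are transverse to the slice at height $h$. Hence
\[
X^k_\tau=\{z:\iota(z,h)\in Z^{k+1}\}
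\]
defines stratifications satisfying (A1) and (A2).

Let $z,e$ be as in (A3), $R=\dist(z,X^{k-1}_\tau)\le1$ and $\hat z=\iota(z,h)$. The flow of $T'$ carries a point $q\in Z^k\cap N_h$ to a point of $Z^k$ in the slice, moving it by at most $2|q-\hat z|$. Therefore $\dist(\hat z,Z^k)\ge h^2R/3$. By (R1) there is a $C$-Lipschitz stratified field $\hat Y$ on $Z$ which vanishes on $Z^k$ and equals $(h^2e,0)$ at $\hat z$.

Since $\hat Y(p)=0$, we have $|\hat Y|\le Ch^2$ on the slice. If $\hat Y_h$ is the last component of $\hat Y$, then $\hat Y-\hat Y_hT'$ is $C$-Lipschitz on the slice and tangent both to it and to the strata. Dilating by $h^{-2}$ gives the field required in (A3).
\end{proof}

\begin{lem}\label{lvol}
$\int_{X\cap\bR^n}\rho^{-1}\,dy\le C\kappa^n$.
\end{lem}

\begin{proof}
Let $\ell_0\ge\dots\ge\ell_{n-1}\ge t$, and let $A$ be the set of $y\in X\cap\bR^n$ with $r_j(y)\le\ell_j$ for all $j$. It is covered by $C$ balls of radius $2\ell_0$. Apply (R3) to $X^j_\tau$ in the ball of radius $3\ell_{j-1}$ concentric with a ball of the previous covering. This shows that the part of $A$ in a ball of radius $2\ell_{j-1}$ is covered by $C(\ell_{j-1}/\ell_j)^j$ balls of radius $2\ell_j$. Thus the $n$-dimensional measure of $A$ satisfies
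\[
|A|\le C\ell_{n-1}^n\prod_{j=1}^{n-1}(\ell_{j-1}/\ell_j)^j=C\ell_0\cdots\ell_{n-1}.
\]
Each of the $O(\kappa^n)$ possible dyadic sizes of $(t+r_j)_j$ therefore contributes $O(1)$ to the integral.
\end{proof}

The next lemma is the reason for stratifying the complex level sets.

\begin{lem}\label{lm}
Let $Y$ be an $M$-Lipschitz stratified field for $(X^k_\tau)$. At all real points of a fixed neighbourhood of $\overline\Omega$, with $f=m-\tau$,
\[
|Y\cdot\nabla m|\le CM|f|\,\big(1+\big|\log|f|\big|\big).
\]
\end{lem}

\begin{proof}
By the Poincar\'e--Lelong formula, $\mu=\Delta\log|f|$ is a constant multiple of the Hausdorff measure $\mathcal H^{2n-2}$ on the complex zero set of $f$, weighted by the order of vanishing. With the Newtonian constant $c_n$, put
\[
P(z)=c_n\int_K|z-\zeta|^{2-2n}\,d\mu(\zeta).
\]
Then $g=\log|f|+P$ is harmonic in the interior of $K$. As $m$ is not constant, the subharmonic functions $\log|m-\tau|$, $\tau\in J$, are bounded in $L^1$ near $K$. Hence $\mu(K)\le C$ and $\|g\|_{L^1(K)}\le C$. It follows that $|g|+|\nabla g|\le C$ near $\overline\Omega$.

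The flow $\phi_v$ of $Y$ is $e^{M|v|}$-bi-Lipschitz and preserves every $\Sigma_{\tau,k}$. It distorts both the kernel and the measure in $P$ by at most $e^{(2n-2)M|v|}$. So $P(\phi_vz)\le e^{4nM|v|}P(z)$ for $v$ of either sign, and $|Y\cdot\nabla P|\le4nMP$ where $f\ne0$. Also $|Y|\le CM$, because $Y(0)=0$. Consequently
\[
\big|Y\cdot\nabla\log|f|\big|\le CM\big(1+\big|\log|f|\big|\big)\quad\text{where }f\neq0.
\]
At real points $Y$ is real by (A1), which gives the claim there. Where $f=0$ the flow stays in $\{f=0\}$, so $Y\cdot\nabla m=0$.
\end{proof}

\begin{lem}\label{lfields}
There are $C$-Lipschitz stratified fields $Y_{j,\alpha}$, $0\le j\le n-1$, $1\le\alpha\le N$, with $N$ independent of $\tau$, such that $Y_{j,\alpha}=0$ on $X^j_\tau$ and
\[
\max_\alpha\dist(Y_{j,\alpha}(y),P)\ge c\,r_j(y)
\]
for every $y\in X$ and every linear subspace $P\subset\bR^{2n}$ of dimension at most $j$.
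\end{lem}

\begin{proof}
Fix $j$ and $z\notin X^j_\tau$, and put $\eta=1/(8C_0\sqrt n)$. Let $k>j$ be the least index with $r_k(z)\le\eta r_{k-1}(z)$; it exists because $r_{2n}=0$. Then $R=r_{k-1}(z)\ge\eta^{2n}r_j(z)$. A point $z'\in X^k_\tau$ nearest to $z$ satisfies $|z-z'|\le\eta R$ and $r_{k-1}(z')\ge R/2$.

Choose orthonormal vectors $e_0,\dots,e_j$ tangent to the stratum at $z'$. By (A3) there are $C_0$-Lipschitz stratified fields $Y_i$ vanishing on $X^j_\tau$ with $Y_i(z')=Re_i/2$. If $\dim P\le j$, then $\dist(e_i,P)\ge n^{-1/2}$ for some $i$. For this $i$,
\[
\dist(Y_i(y),P)\ge\frac{R}{2\sqrt n}-2C_0\eta R=\frac{R}{4\sqrt n},\qquad |y-z|\le\eta R.
\]
So the desired inequality holds on $B(z,c_0r_j(z))$, where $c_0=\eta^{2n+1}$. Multiply the $Y_i$ by a standard cutoff which equals $1$ on this ball and is supported in $B(z,r_j(z)/2)$. The products are still $C$-Lipschitz, since $|Y_i|\le Cr_j$.

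Take a Whitney covering of $X\setminus X^j_\tau$ by balls $B(z,c_0r_j(z))$ such that each enlarged ball $B(z,r_j(z)/2)$ meets a bounded number of the others. The enlarged balls split into a bounded number of families of disjoint balls. For each family and each $i$, add up the corresponding fields.
\end{proof}

Let
\[
\mathcal B=\{y\in\bR^n:\ \dist(y,\Omega)\le2t,\ |m(y)-\tau|\le2t\kappa^2\}.
\]

\begin{lem}\label{lmaps}
There are a random homeomorphism $H$ of $X$ and a random vector $\xi\in\bR^n$, $|\xi|\le C\kappa^{-4}$, such that $H$ and $G(y)=H(y+t\xi)$ have the following properties.
\begin{itemize}
\item[(i)] $H$ preserves each stratum, and $H$ and $H^{-1}$ are $2$-Lipschitz.
\item[(ii)] If $y\in\mathcal B$ and $T\in\{G,G^{-1},H^{-1}\}$, then $|m(Ty)-m(y)|\le t/2$ and $W(Ty)\asymp W(y)$.
\item[(iii)] If $y\in\mathcal B$ and $g\ge0$ is a Borel function on $\bR^n$, then $\bE\,g(Gy)\le C\kappa^{4n}\rho(y)^{-1}\int g$.
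\end{itemize}
\end{lem}

\begin{proof}
Put $\epsilon=\kappa^{-4}$. Let the numbers $v_{j,\alpha}$ and $\xi_i$ be independent and uniform on $[0,\epsilon]$. Set
\[
H=\Phi_0\circ\Phi_1\circ\dots\circ\Phi_{n-1},\qquad
\Phi_j=\exp(v_{j,1}Y_{j,1})\circ\dots\circ\exp(v_{j,N}Y_{j,N}).
\]
Any composition of some of these flows differs from the identity by a $C\epsilon$-Lipschitz map. This proves (i).

As long as $|m-\tau|\le3t\kappa^2$, Lemma \ref{lm} bounds the derivative of $m$ along each flow by $Ct\kappa^3$. The total time is $O(\epsilon)$, so the flows change $m$ by $O(t/\kappa)$. The translation changes it by $O(\epsilon t)$. By (i), each $t+r_j$ changes by a bounded factor. This proves (ii).

For (iii), put $\ell_j=t+r_j(y)$. We select one parameter $p_j$ and one vector $b_j$ for each $j=0,\dots,n-1$ in turn. Let $P_j$ be the span of $b_0,\dots,b_{j-1}$.
\begin{itemize}
\item If $r_j(y)\ge t$, take $\alpha$ with $\dist(Y_{j,\alpha}(y),P_j)\ge cr_j(y)$, and put $p_j=v_{j,\alpha}$, $b_j=Y_{j,\alpha}(y)/\ell_j$.
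\item If $r_j(y)<t$, take a coordinate vector $e_i$ of $\bR^n$ with $\dist(e_i,P_j)\ge n^{-1/2}$, and put $p_j=\xi_i$, $b_j=te_i/\ell_j$.
\end{itemize}
In both cases $|b_j|\le C$ and $\dist(b_j,P_j)\ge c$. So the parameters $p_j$ are distinct, and the matrix with columns $b_j$ has a bounded inverse.

We claim that adding $h$ to $p_j$, whatever the values of the other parameters, changes $G(y)$ by
\begin{equation}\label{incr}
h\,\ell_j\,(b_j+O(\epsilon)).
\end{equation}
This is clear if $p_j=\xi_i$. If $p_j=v_{j,\alpha}$, the order of the flows matters. The field $Y_{j,\alpha}$ and all those acting before it vanish on $X^j_\tau$, so they are bounded by $Cr_j$. By Gronwall's inequality, the moving point stays within $C\epsilon\ell_j$ of $y$ until the flow of $Y_{j,\alpha}$ is finished. During that flow $Y_{j,\alpha}=\ell_j(b_j+O(\epsilon))$. The later maps differ from the identity by a $C\epsilon$-Lipschitz map, and \eqref{incr} follows.

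Now freeze the parameters which were not selected. Changing the $p_j$ one at a time, \eqref{incr} shows that $(\ell_jp_j)_j\mapsto G(y)$ is injective with a $C$-Lipschitz inverse. Thus, for a Borel set $A\subset\bR^n$, the probability that $G(y)\in A$ is at most $C\epsilon^{-n}|A|/(\ell_0\cdots\ell_{n-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
The {\it cost} of a path $\gamma$ starting at $x$ is $W(x)^{1/2}\int_\gamma W^{-1/2}|dy|$. This is the integral in \eqref{Lam}.

\begin{lem}\label{lpath}
\begin{itemize}
\item[(i)] Each $x\in\overline\Omega$ is joined to $\partial\Omega$ by a path in $\overline\Omega\cap\{m\ge m(x)\}$ of length at most $C$. The same holds in a slightly larger subanalytic open set $\Omega'\supset\overline\Omega$.
\item[(ii)] Such a path costs at most $Cs^{n/2}$, and $ct\le\Lambda(s)\le Cs^{n/2}$.
\item[(iii)] A path of cost at most $s^n$, starting where $|m-\tau|\le2t$, stays in $\{m>\tau-t\kappa^2\}$.
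\end{itemize}
\end{lem}

\begin{proof}
(i) Let $D$ be the component of $\overline\Omega\cap\{m\ge m(x)\}$ containing $x$. This set has finitely many components. So a point of $\Omega$ where $m|_D$ is maximal would be a local maximum of $m$. By \eqref{H}, $D$ meets $\partial\Omega$, and (R2) bounds the length.

(ii) The upper bounds follow from (i) and $t^n\le\rho\le C$. Any path of length at least $t$ costs at least $ct$, which gives the lower bound.

(iii) Just before reaching the level $\tau-t\kappa^2$, the path would travel a length $t$ with integrand at least $ct^{n/2}e^{\kappa^2}$. That costs more than $s^n$.
\end{proof}

We begin with the upper bound for the eigenvalue.

\begin{lem}\label{lup}
$\lambda_1(s)\le C\kappa^{5n}\Lambda(s)^{-2}$.
\end{lem}

\begin{proof}
For given $\tau$, let $d(y)$ be the infimum of $\int_\gamma W^{-1/2}|dy|$ over the paths in $\overline\Omega$ from $y$ to $\partial\Omega$. Choose $\tau$ and $x$ as in \eqref{Lam} with $W(x)^{1/2}d(x)\ge\Lambda/2$. We have $d\in H^1_0(\Omega)$ and $|\nabla d|\le W^{-1/2}$. So Lemma \ref{lvol} gives
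\begin{equation}\label{en}
\int_\Omega|\nabla d|^2e^{2sm}\le C\kappa^n.
\end{equation}

Next we show that $d(Gx)\ge c\,d(x)$ for every realization of $G$. Since $\Lambda\ge ct$, we have $\dist(x,\partial\Omega)\ge ct$. The segment from $x$ to $x'=x+t\xi$ therefore lies in $\Omega$, and it costs $o(t)$. Hence $d(x')\ge d(x)/2$.

Take a path from $Gx=Hx'$ to $\partial\Omega$ with $\int W^{-1/2}\le2d(Gx)$, and stop it if it reaches the level $\tau+t\kappa^2$. By Lemma \ref{lpath} it lies in $\mathcal B$. By Lemma \ref{lmaps}, its image under $H^{-1}$ is a path in $\overline\Omega$ from $x'$ with $\int W^{-1/2}\le Cd(Gx)$. This image ends on $\partial\Omega$ or in $\{m\ge\tau+t\kappa^2-t\}$. In the second case, continue it to $\partial\Omega$ by Lemma \ref{lpath}(i). This adds at most $Cs^{n/2}e^{-s\tau-\kappa^2}$ to the integral, which is $o(d(x))$ because $d(x)\ge ct\,e^{-s\tau}$. Thus $d(Gx)\ge c\,d(x)$.

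Lemma \ref{lmaps}(ii) and (iii) now yield
\[
\Lambda^2\le4W(x)d(x)^2\le C\rho(x)\,\bE\big[(d^2e^{2sm})(Gx)\big]\le C\kappa^{4n}\int_\Omega d^2e^{2sm}.
\]
Combining this with \eqref{en} and \eqref{var} proves the lemma.
\end{proof}

\begin{lem}\label{llow}
$\lambda_1(s)\ge c\,\kappa^{-5n-2}\Lambda(s)^{-2}$.
\end{lem}

\begin{proof}
Let $\varphi\in C_c^\infty(\Omega)$, extended by zero, with $\int\varphi^2e^{2sm}=1$. Put $E=\int|\nabla\varphi|^2e^{2sm}$, and let $E_\tau$ be the same integral over $\{|m-\tau|\le3t\kappa^2\}$. Fix $\tau\in J$ and set
\[
F(y)=\big(\bE\,\varphi(Gy)^2\big)^{1/2},\qquad
S=\{x:\ \dist(x,\Omega)\le t,\ |m(x)-\tau|\le t\}.
\]

{\it Step 1. The estimate along a path.} For $y\in\mathcal B$, Lemma \ref{lmaps} gives
\[
\bE\,|\nabla\varphi(Gy)|^2\le C\kappa^{4n}W(y)^{-1}E_\tau,\qquad F(y)^2\le C\kappa^{4n}W(y)^{-1}.
\]
Let $\gamma$ be a path in $\mathcal B$ from $x$ to $y$. Integrate $\nabla\varphi$ along $G\circ\gamma$ and apply Minkowski's inequality. Since $G$ is $2$-Lipschitz,
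\begin{equation}\label{oned}
F(x)\le F(y)+C\kappa^{2n}E_\tau^{1/2}\int_\gamma W^{-1/2}|dz|.
\end{equation}

{\it Step 2. The choice of the path.} We claim that each $x\in S$ is the starting point of a path in $\mathcal B$ of cost at most $C\Lambda$, whose endpoint $y$ satisfies $\dist(y,\Omega)\ge t$ or $m(y)=\tau+t\kappa^2$.

If $x\notin\Omega$, use the outer normal segment of length $t$. It costs at most $Ct\le C\Lambda$. If $x\in\Omega$, take a path to $\partial\Omega$ of cost at most $2\Lambda$, and stop it if it reaches the level $\tau+t\kappa^2$. It lies in $\mathcal B$ by Lemma \ref{lpath}. If it is not stopped, append the outer normal segment of length $t$. This segment costs at most a constant times the last portion of length $t$ of the path, or at most $Ct$ if the path is shorter than $t$. The claim follows.

If $\dist(y,\Omega)\ge t$, then $Gy\notin\Omega$, so $F(y)=0$. If $m(y)=\tau+t\kappa^2$, then $W(x)/W(y)\le Cs^ne^{-2\kappa^2}$. In both cases Step 1 gives
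\begin{equation}\label{point}
W(x)F(x)^2\le C\kappa^{4n}\big(\Lambda^2E_\tau+s^ne^{-2\kappa^2}\big),\qquad x\in S.
\end{equation}

{\it Step 3. Integration.} By Lemma \ref{lmaps}, every $G^{-1}$ maps $\Omega\cap\{|m-\tau|\le t/2\}$ into $S$. Change variables, average over $G$, and use \eqref{point} and Lemma \ref{lvol}:
\[
\int_{|m-\tau|\le t/2}\varphi^2e^{2sm}\le C\int_S\frac{WF^2}{\rho}\le C\kappa^{5n}\big(\Lambda^2E_\tau+s^ne^{-2\kappa^2}\big).
\]
Sum over the $O(s)$ levels $\tau\in t\mathbb Z\cap J$. Since $\sum E_\tau\le C\kappa^2E$, we obtain $1\le C\kappa^{5n+2}\Lambda^2E+o(1)$.
\end{proof}

Theorem \ref{th1} follows from Lemmas \ref{lup} and \ref{llow}.

\subsection{Proof of Theorem \ref{th2}}

{\it Existence of the limit.} We adapt the chains of Kurdyka and Orro \cite{KO} to weighted lengths. Let $\eta$ be the reciprocal of a positive integer, and put $q=n+2$. For $(s,\tau,x)$ as in \eqref{Lam}, let $\omega=(W(x)/W)^{1/2}$ on $\overline\Omega$. This is a definable family of functions. A path from $x$ which meets $\{\omega\ge s^q\}$ costs at least $cs^{q-1}$, so nearly optimal paths avoid this set.

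Apply (R2) to $\{\omega\le s^{-q}\}$ and to the sets $\{s^{k\eta}\le\omega\le s^{(k+1)\eta}\}$, $-q\le k\eta<q$. We obtain at most $p$ closed pieces $D$, where $p$ depends on $\eta$ but not on $(s,\tau,x)$. Give each piece the weight $\omega_D=s^{-q}$ or $\omega_D=s^{(k+1)\eta}$, respectively.

Consider chains $x=y_0,\dots,y_l\in\partial\Omega$ with $l\le2^p$, where $y_i$ and $y_{i+1}$ lie in a common piece $D_i$. Define $\tilde\Lambda(s)$ as in \eqref{Lam}, with the infimum over paths replaced by the infimum of $\sum\omega_{D_i}|y_{i+1}-y_i|$ over chains. Then $\tilde\Lambda$ is definable, and $\Lambda\le C\tilde\Lambda$ by (R2).

Conversely, take a nearly optimal path, and let $D$ be a piece of least weight among those covering it. Replace the portion between its first and last visits to $D$ by one link. If $\omega_D=s^{-q}$, this link contributes $O(s^{-q})$. Otherwise $\omega\ge s^{-\eta}\omega_D$ on that portion, so the link contributes at most $s^\eta$ times its cost. The two remaining portions are covered by the other pieces, and we repeat the procedure on them. This produces a chain with fewer than $2^p$ links. Hence
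\[
\tilde\Lambda\le2s^\eta\Lambda+Cs^{-q}\le Cs^\eta\Lambda.
\]

The bounded definable function $\log\tilde\Lambda/\log s$ has a limit at infinity. So the upper and lower limits of $\log\Lambda/\log s$ differ by at most $\eta$, which is arbitrary. The second expression for $\sigma(m)$ follows from Theorem \ref{th1}.

\smallskip
{\it The universal bound.} Put $\delta=s^{-1/2}$ and
\[
\Psi(y)=y+2\delta\,\nabla m(y)\,\big(|\nabla m(y)|^2+\delta^2\big)^{-1/2}.
\]
This map is $C$-Lipschitz near $\overline{\Omega'}$. Let $Q_y\subset B(y,3\delta)$ be the convex hull of $y$ and $B(\Psi(y),\delta)$. For $z\in Q_y$ we have $\nabla m(y)\cdot(z-y)\ge-\delta^2$, as one sees by separating the cases $|\nabla m(y)|\ge\delta$ and $|\nabla m(y)|<\delta$. Taylor's formula gives
\begin{equation}\label{cone}
m\ge m(y)-Ct\quad\text{on }Q_y.
\end{equation}

Let $\varphi\in C_c^\infty(\Omega)$ and $E=\int|\nabla\varphi|^2e^{2sm}$, and let $\bar\varphi(y)$ be the mean of $\varphi$ over $B(\Psi(y),\delta)$. By the usual potential estimate on a convex set,
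\[
|\varphi(x)-\bar\varphi(x)|\le C\int_{Q_x}|\nabla\varphi(z)|\,|x-z|^{1-n}\,dz.
\]
Hence \eqref{cone} and Young's inequality give $\int_\Omega|\varphi-\bar\varphi|^2e^{2sm}\le C\delta^2E$.

Given $x\in\Omega$, take a chain $x=y_0,\dots,y_l\in\partial\Omega'$ in $\overline{\Omega'}\cap\{m\ge m(x)\}$ with steps at most $\delta$ and $l$ minimal. By Lemma \ref{lpath}(i), $l\le C/\delta$. By minimality, $|y_i-y_j|>\delta$ when $|i-j|\ge2$, so the balls $B_i=B(y_i,4\delta)$ have bounded overlap. On the segment $[y_i,y_{i+1}]$ we have $m\ge m(x)-Ct$. Differentiating $\bar\varphi$ along it and using \eqref{cone}, we get
\[
|\bar\varphi(y_i)-\bar\varphi(y_{i+1})|\le C\delta^{1-n/2}e^{-sm(x)}\Big(\int_{B_i}|\nabla\varphi|^2e^{2sm}\Big)^{1/2}.
\]
As $\bar\varphi(y_l)=0$, the Cauchy--Schwarz inequality gives $\bar\varphi(x)^2e^{2sm(x)}\le C\delta^{1-n}E$. Integrating over $\Omega$ yields $\lambda_1(s)\ge c\,s^{-(n-1)/2}$ for large $s$. By continuity and positivity of $\lambda_1$, this holds for all $s\ge1$.

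\smallskip
{\it Sharpness.} We use examples of the kind found in \cite{JT}. Write $x=(x',y)\in\bR^{n-1}\times\bR$, let $p\ge3$ be odd, and let $\Omega$ be a ball centred at $0$. The polynomial
\[
m=y^{p^2}-|x'|^{2p}-|x'|^2y^{2p}
\]
has the origin as its only critical point, and this is not an extremum. Test \eqref{var} with $\varphi=\chi(y/t^{1/p^2})\chi_1(x')$, where $\chi,\chi_1$ are fixed cutoffs equal to $1$ near $0$.

The region $|x'|,|y|\le t^{1/(2p)}$ contributes at least $c\,t^{n/(2p)}$ to the denominator. The derivative of $\chi_1$ contributes an exponentially small amount to the numerator. Integrating the Gaussian in $x'$, we find that the derivative of $\chi$ contributes at most $Ct^{(n-1)(1/2-1/p)-1/p^2}$. So $2\sigma(m)\le-(n-1)/2+O(1/p)$, which completes the proof. \qed

\section{The vector fields: Proof of Theorems \ref{th3} and \ref{th4}}

\subsection{Proof of Theorem \ref{th3}}
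The Fourier transform in $\theta$, with dual variable $\zeta$, turns $(L_j)_j$ into $D_\zeta=\nabla-\zeta\nabla m$. By \eqref{var}, the best constant in $\|D_\zeta w\|^2\ge\lambda\|w\|^2$ is $\lambda_1(|\zeta|,\pm m)$, where $\pm$ is the sign of $\zeta$. It is positive and continuous in $\zeta$. We claim that \eqref{loss}, and also \eqref{sub} when $0<\varepsilon\le1$, is equivalent to
\begin{equation}\label{equiv}
\lambda_1(s,\pm m)\ge c\,s^{2\varepsilon}\quad\text{for both signs and all large }s.
\end{equation}

Plancherel's theorem shows that \eqref{equiv} implies \eqref{loss}. It also gives \eqref{sub}, because
\[
\|w\|_{H^\varepsilon}\le\|w\|^{1-\varepsilon}\|w\|_{H^1}^\varepsilon\le C\big(\|D_\zeta w\|+(1+|\zeta|)^\varepsilon\|w\|\big).
\]
Conversely, insert $u=w(x)\chi(\theta)e^{i\zeta\theta}$ in \eqref{sub}, where $\chi\in C_c^\infty(-1,1)$ is fixed. This gives $|\zeta|^\varepsilon\|w\|\le C(\|D_\zeta w\|+\|w\|)$, hence \eqref{equiv}. For \eqref{loss}, use $k^{-1/2}\chi(\theta/k)$ in place of $\chi(\theta)$ and let $k\to\infty$.

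All three assertions now follow from Theorem \ref{th2}. \qed

\subsection{Proof of Theorem \ref{th4}}
The only critical point of $m_b$ is the origin, and it is not an extremum. Put $\phi=z^4+y^4z^2$. For $-m_b$, the $z$-derivative alone gives
\[
\int|w_z-s\phi_zw|^2=\int\big(w_z^2+s^2\phi_z^2w^2+s\phi_{zz}w^2\big)\ge\int\big(w_z^2+12sz^2w^2\big)\ge\sqrt{12s}\int w^2 .
\]
So $\sigma(-m_b)\ge1/4$. It remains to show that
\begin{equation}\label{goal}
\lambda_1(s,m_b)\approx s^{(2b-1)/48},
\end{equation}
where $\approx$ and $\lesssim$ allow factors which are powers of $\kappa$. We argue directly, integrating out $z$ and then $y$.

Two standard tools are used. The first is Muckenhoupt's inequality \cite{Mu}: if $f$ vanishes at one end of an interval carrying a weight $q$, then $\int f^2q\le4B\int f'^2q$. Here
\[
B=\sup_y\iint\frac{q(y')}{q(y'')}\,dy'\,dy'',
\]
where $y''$ lies between that end and $y$, and $y'$ lies beyond $y$. Applied on both sides of a base point, it also bounds Poincar\'e constants.

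The second is the two-scale decomposition, as in \cite{GOVW}. Let $p(\xi,\eta)$, $\eta\in\bR$, be a weight with marginal $\bar p(\xi)$, whose conditional laws have Poincar\'e constants $P(\xi)$. Let $\bar\varphi(\xi)$ be the conditional mean of $\varphi$. For $D=\partial_{\xi_i}+\beta\partial_\eta$ with $\beta=\beta(\xi)$, integration by parts in $\eta$ gives
\[
\partial_{\xi_i}\bar\varphi=\overline{D\varphi}+{\rm Cov}(\varphi,D\log p).
\]
Suppose that for each $\xi$ and $i$ there is $|\beta|\le C$ with $P\Var(D\log p)\le C$. Then
\begin{equation}\label{two}
\int|\nabla\bar\varphi|^2\bar p\le C\int|\nabla\varphi|^2p,\qquad
\int\varphi^2p\le\sup P\int|\nabla\varphi|^2p+\int\bar\varphi^2\bar p.
\end{equation}

Let $R$ be the radius of $\Omega$, so that $|x|\le R$, and put
\[
h=t^{1/12},\qquad x_0=t^{1/96},\qquad a=x^8,\qquad\vartheta=2sx^{96}.
\]

{\it Step 1. The variable $z$.} We have
\[
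g(y):=\int e^{-2s\phi}\,dz\asymp t^{1/4}\big(1+t^{-1/8}|y|\big)^{-2}.
\]
The conditional moments satisfy $\overline{z^{2k}}\le C_kg^{2k}$, and Muckenhoupt's inequality with base point $0$ gives $P\le Cg^2\le Ct^{1/2}$. The part of $\partial_y(2sm_b)$ depending on $z$ is $-8sy^3z^2$, while $\partial_xm_b$ does not depend on $z$. Since $P\,s^2y^6g^4\le Ct^{1/4}$, \eqref{two} applies with $\beta=0$. Moreover
\[
|g'/g|\le Cs|y|^3g^2\le C/(t^{1/8}+|y|).
\]

{\it Step 2. The variable $y$.} The weight is now $e^{b\vartheta}q(y)$, with $q(y)=g(y)e^{-2s(y+a)^{12}}$. If $y''$ lies between $-a$ and $y'$, then
\[
q(y')/q(y'')\le C\big(1+t^{-1/8}|y'-y''|\big)^2e^{-2s|y'-y''|^{12}}.
\]
Muckenhoupt's inequality with base point $-a$ gives $P\le Ch^4t^{-1/4}=Ct^{1/12}$.

The conditional probability of $|y+a|\ge rh$ is at most $Cs^{1/4}e^{-r^{12}}$ for $r\ge1$. So the region $|y+a|\ge h\kappa$ is negligible in the variances below.
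\begin{itemize}
\item If $a\le2h\kappa$, take $\beta=0$. The part of $D\log p$ depending on $y$ is $-24s(y+a)^{11}a'$, which is $O(\kappa^{12}/x_0)$.
\item If $a\ge2h\kappa$, take $\beta=-a'$. That part is now $-a'g'/g$, which is $O(1/|x|)$, hence $O(1/x_0)$.
\end{itemize}
In both cases $P\Var(D\log p)\le C\kappa^{24}t^{1/12-1/48}\le C$, so \eqref{two} applies again.

{\it Step 3. The remaining weight.} Let $Z(x)=e^{b\vartheta}\int q\,dy$. We claim that $Z\approx Z_1+Z_2$, where
\[
Z_1=t^{3/8}e^{-(1-b)\vartheta},\qquad Z_2=t^{5/12}(1+a/h)^{-2}e^{b\vartheta}.
\]
If $a\ge2h\kappa$, then $\int q\asymp hg(a)$ by the concentration just noted. This gives $Z\asymp Z_2$, and $Z_1\le Z_2$ in this range.

Let $a\le2h\kappa$. On $|y|\le h\kappa^{-11}$ we have $2s(y+a)^{12}=\vartheta+O(1)$, so this interval contributes $\asymp Z_1$. The other values of $y$ contribute at most $Ce^{b\vartheta}t^{1/2}\kappa^{11}/h\approx Z_2$. The interval $|y+a|\le h$ contributes at least $c\,e^{b\vartheta}t^{1/2}/(h\kappa^2)\approx Z_2$. The claim follows.

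{\it Step 4. Conclusion.} By Steps 1 and 2, and Muckenhoupt's inequality for the even weight $Z$,
\[
\lambda_1(s)^{-1}\le Ct^{1/12}+C\sup_{0<x<R}\Big(\int_0^xZ\Big)\Big(\int_x^RZ^{-1}\Big).
\]
The substitution $x=x_0\xi$ shows that $\int_0^\infty Z_1\le Cx_0t^{3/8}$ and $(\int_0^xZ_2)(\int_x^RZ_2^{-1})\le Cx_0^2$. Where $\vartheta\le\kappa^2$, we have
\[
Z_1+Z_2\ge Z_1^bZ_2^{1-b}\approx t^{3/8+(1-b)/24}.
\]
The region $\vartheta\ge\kappa^2$ contributes less than any power of $t$ to $\int Z^{-1}$. Therefore $\int_0^RZ^{-1}\lesssim x_0t^{-3/8-(1-b)/24}$, and
\[
\lambda_1(s)^{-1}\lesssim x_0^2\,t^{-(1-b)/24}=t^{(2b-1)/48}.
\]

For the opposite bound, let $f(x)$ equal $1$ where $\vartheta\le\kappa/24$, equal $0$ where $\vartheta\ge\kappa/24+1$, and be affine on the two intervals between. These intervals have length $\approx x_0$, and on them $Z\approx t^{3/8+(1-b)/24}$. Test \eqref{var} with $f(x)$ times a fixed cutoff in $(y,z)$ equal to $1$ near $0$. The cutoff causes only exponentially small errors. The numerator is $\lesssim x_0^{-1}t^{3/8+(1-b)/24}$, and the denominator is at least a constant times $x_0t^{3/8}$. This proves \eqref{goal}, and Theorem \ref{th4} follows from Theorem \ref{th3}. \qed

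\end{document}
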